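\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\nr}[1]{\lVert #1\rVert}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\title{Generic everywhere regularity for manifold constrained minimizers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
Energy minimizing maps from an $n$-dimensional domain into suitable ellipsoids are shown to have no singular points when the external field is generic in $C^{j}$. Both $n$ and $j$ are arbitrary. The ellipsoids have large dimension, and the ratio of their axes can be arbitrarily close to one. Quantitatively, a perturbation of size $\eta$ removes the singularities and bounds the gradient by a power of $1/\eta$.
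\end{abstract}

\tableofcontents

\section*{Introduction}
The aim of this paper is to remove the singular set of a manifold constrained minimizer by an arbitrarily small change of the data, in every dimension. The functional is
\begin{equation}\label{energy}
W^{1,2}_{\varphi}(\Omega,\m)\ni w\mapsto \E_f(w):=\int_\Omega\Big(\frac12|Dw|^2-f\cdot w\Big)\,dx .
\end{equation}
Here $\Omega\subset\R^n$, $n\ge3$, is a bounded Lipschitz domain, $\varphi$ is the boundary datum and $f$ is an external field. The target $\m\subset\R^N$ is an ellipsoid with many shortest axes and with $K$ equal longer ones; see (M1)--(M2) in Section \ref{S1}. The ratio $\theta^{-1/2}>1$ of the two lengths may be as close to one as we wish. For $f=0$ and $n\ge7$ these targets admit minimizers with an $(n-7)$-dimensional singular set. We prove that, when $K$ is large, the singular set is empty for generic $f$.

Regularity theory for constrained minimizers has mostly been concerned with the size of the singular set. The basic estimates are due to Schoen \& Uhlenbeck \cite{SU82} for the Dirichlet energy, and to Hardt \& Lin \cite{HL} and Luckhaus \cite{Luc} for the $p$-energy. De Filippis \cite{DF} extended them to variable exponents and highly connected targets, and Naber \& Valtorta \cite{NV} proved rectifiability and measure bounds. For fixed data, high connectivity of the target does not prevent singularities. For the sphere $\mathbb S^k$ the optimal bound on the dimension of the singular set is $n-7$ for all $k\ge7$, even if $k\ge n$ and no topological obstruction is present \cite{JK,SU84,LW,Li1}. The equator map is a singular minimizer for ellipsoids too \cite{Bal,Hel}.

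It is then natural to ask whether such singularities survive a perturbation of the data. For area minimizing hypersurfaces they do not in ambient dimension $8$, by Hardt \& Simon \cite{HS} and Smale \cite{Sma}, nor in dimensions $9$ to $11$, by Chodosh, Mantoulidis, Schulze \& Wang \cite{CMS,CMSW}. For harmonic maps the question was studied by McIntosh \& Simon \cite{MS}. The closest result to ours is a recent theorem of Li \cite{Li2}: for $n=7$, $k\ge7$ and generic boundary data, stable stationary harmonic maps into $\mathbb S^k$ are smooth. It follows from a general principle for analytic targets, valid in the first dimension in which singularities can occur. In that dimension singularities are isolated and tangent maps are unique by Simon's theorem \cite{Sim}. In higher dimensions the first property fails and the second is not known. Our first result needs neither.

\begin{theorem}\label{T1}
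Given $n\ge3$, an integer $j\ge0$ and $\theta\in(0,1)$, there is $K_0=K_0(n,\theta,j)$ with the following property. Let $\m$ satisfy \textnormal{(M1)--(M2)} with $K\ge K_0$. Let $f_0\in C^\infty(\overline\Omega,\R^N)$, let $u$ be a minimizer of $\E_{f_0}$ and let $\Omega'\Subset\Omega$. Then there is $\kappa<\infty$ such that for every small $\eta>0$ one can find a field $f$ with
\[
\nr{f-f_0}_{C^j(\overline\Omega)}\le\eta
\]
for which every minimizer $v$ of $\E_f$ is of class $C^1$ near $\overline{\Omega'}$ and satisfies
\[
\nr{Dv}_{L^\infty(\Omega')}\le\eta^{-\kappa},\qquad \nr{v-u}_{W^{1,2}(\Omega')}\le\eta .
\]
\end{theorem}

In particular, taking $f_0=0$, every minimizing harmonic map into $\m$ is locally a strong limit of regular minimizers whose fields tend to zero in $C^j$. A compactness argument then gives generic regularity.

\begin{theorem}\label{T2}
Let $n,j,\theta$ and $\m$ be as in Theorem \ref{T1}, and let $\varphi\in W^{1,2}(\Omega,\m)$.
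\begin{itemize}
\item[i.] For every $\Omega'\Subset\Omega$, the fields $f$ such that some minimizer of $\E_f$ has a singular point in $\overline{\Omega'}$ form a closed, nowhere dense subset of $C^j(\overline\Omega,\R^N)$.
\item[ii.] For all $f$ in a dense $G_\delta$ subset of $C^j(\overline\Omega,\R^N)$, the functional $\E_f$ has exactly one minimizer, and this minimizer belongs to $C^{j+1,\beta}_{\loc}(\Omega,\m)$ for every $\beta\in(0,1)$.
\end{itemize}
\end{theorem}

We know of no earlier generic everywhere regularity theorem for harmonic maps that allows non-isolated singularities or arbitrarily large $n$. Some lower bound on the dimension of $\m$ is necessary: if $N=n$, a boundary datum of nonzero degree forces singularities for every $f$. Our theorems do not contain Li's. They do not cover the round sphere $\theta=1$, and they perturb the field rather than the boundary datum. We leave both of these problems open, as well as the case of $p$- or $p(x)$-growth.

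The proof uses no blow-up. The components of a minimizer along the longer axes all solve scalar equations with one and the same potential, and stability along the short axes makes this potential strictly subcritical. If $K$ is large, each ball of radius $r$ then has a direction in which $u$ is smaller than a prescribed power of $r$. We push $u$ in all these directions at once. A two-sided comparison shows that every minimizer of the new functional follows the push. It therefore has a positive component on each ball, and this rules out singularities.

Several ingredients have well-known ancestors. Averaging the stability inequality over ambient directions is as in \cite{SU84,LW}. The idea that a large target has unused directions appears in Karpukhin \& Stern \cite{KS} and in \cite{Li1}. Our determinant count is modelled on those of Colding \& Minicozzi \cite{CM} and Kleiner \cite{Kle}. Smoothing by a positive solution of a linear equation goes back to \cite{HS,MS}. What is new here is the use of high order smallness in place of an asymptotic analysis, and the simultaneous control of all minimizers in Steps 4--6 of Section \ref{S32}.

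\section{Notation, assumptions and setting}\label{S1}
We write $B_\rr(x)$ for open balls in $\R^n$ and omit the centre when it is clear. We set $2^*:=2n/(n-2)$. Let $A$ be a symmetric positive definite $N\times N$ matrix with largest eigenvalue $1$, and put
\[
|y|_A^2:=Ay\cdot y,\qquad \m:=\{y\in\R^N: |y|_A=1\}.
\]
For a given $\theta\in(0,1)$ we assume:
\begin{itemize}
\item[(M1)] the eigenvalue $1$ has multiplicity $m>10/(1-\theta)$;
\item[(M2)] $\theta$ is an eigenvalue of $A$, with eigenspace $Z$ of dimension $K$.
\end{itemize}
The other eigenvalues, if any, are unrestricted. The model case is $A=\operatorname{diag}(I_m,\theta I_K)$.

We fix $\varphi\in W^{1,2}(\Omega,\m)$ and set $W^{1,2}_\varphi(\Omega,\m):=W^{1,2}(\Omega,\m)\cap(\varphi+W^{1,2}_0(\Omega,\R^N))$.

\begin{definition}
For $f\in L^\infty(\Omega,\R^N)$, a \emph{minimizer} of $\E_f$ is a map at which \eqref{energy} attains its minimum. A point of $\Omega$ is \emph{regular} if the minimizer is $C^1$ near it, and \emph{singular} otherwise.
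\end{definition}

Minimizers exist by the direct method. Comparison with $\varphi$ bounds their $W^{1,2}$-norms uniformly for $\nr f_\infty\le L$.

We use two kinds of constants. The letter $C$ denotes constants that depend only on $n,\theta,j$. The letter $c$ denotes constants that may also depend on $A,\Omega,\varphi,L$, on fixed subdomains, and on $f_0$ and $u$ in Theorem \ref{T1}. Since $K$ is chosen last, it is essential that the exponents $b,q,P,\gamma$ below depend only on $n,\theta,j$. We call such numbers \emph{structural}.

For a ball $B$ and a distribution $H$ on $B$ we set
\[
\nr H_{-1,B}:=\sup\{\langle H,\phi\rangle:\phi\in C_c^\infty(B),\ \nr{D\phi}_{L^2}\le1\}.
\]

\begin{definition}
Let $\eps:=(1-\theta)/(1+\theta)$ and let $B$ be a ball of radius $R\le1$. A function $V\in L^1(B)$ is \emph{subcritical} in $B$ if $V\ge-R^{-2}$ and
\begin{equation}\label{sub}
\int_B|V|\phi^2\,dx\le(1-\eps)\int_B|D\phi|^2\,dx\qquad\text{for all }\phi\in W^{1,2}_0(B).
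\end{equation}
We write $L_V:=-\Delta-V$.
\end{definition}

A subcritical potential remains subcritical in smaller balls. If $g\in W^{1,2}(B)$, then by \eqref{sub} the distribution $L_Vg$ can be tested with any compactly supported function in $W^{1,2}(B)$.

\section{Preliminaries}
We first recall the regularity results that we use. We then prove three estimates for the operator $L_V$.

\subsection{Known results}
A minimizer of $\E_f$ minimizes the Dirichlet energy on each ball $B_\rr\subset\Omega$ up to an error $c\rr^n$. The next statement is the small energy theorem in the presence of a lower order term; see \cite[Theorem 3.1]{SU82} and \cite{Luc,CL}. The derivative bounds follow from the H\"older estimate by the standard theory of systems with quadratic growth \cite{GM}.

\begin{proposition}\label{epsreg}
There are $\eps_0,r_0,c>0$, depending on $n,A,L$, with the following property. Let $\nr f_\infty\le L$, let $u$ be a minimizer of $\E_f$, and suppose that
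\[
B_\rr\subset\Omega,\qquad \rr\le r_0,\qquad \rr^{2-n}\int_{B_\rr}|Du|^2\,dx\le\eps_0 .
\]
Then $u\in C^1(B_{\rr/2})$ and $|Du|\le c/\rr$ in $B_{\rr/2}$. If $f\in C^j(\overline\Omega,\R^N)$, then $u\in C^{j+1,\beta}(B_{\rr/4})$ for all $\beta<1$, and $|D^iu|\le c\rr^{-i}$ in $B_{\rr/4}$ for $i\le j+1$, where $c$ also depends on $j$ and $\nr f_{C^j}$.
\end{proposition}

We shall use Gehring's lemma \cite[Chapter 6]{Giu}. Its gain of integrability depends only on the dimension, the exponents and the multiplicative constant in the reverse H\"older inequality. We also need the following iteration lemma.

\begin{lemma}[{\cite[Lemma 6.1]{Giu}}]\label{iter}
Let $\Phi\ge0$ be bounded on $[R_1,R_2]$, and assume that $\Phi(s)\le\frac12\Phi(t)+A_1(t-s)^{-\beta}+A_2$ whenever $R_1\le s<t\le R_2$. Then $\Phi(R_1)\le c(\beta)\big(A_1(R_2-R_1)^{-\beta}+A_2\big)$.
\end{lemma}

\subsection{Some linear estimates}
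Let $V$ be subcritical in $B$, let $g\in W^{1,2}(B)$, and let $\zeta\in C_c^\infty(B)$ with $0\le\zeta\le1$. We have
\begin{equation}\label{id}
\langle L_Vg,\zeta^2g\rangle=\int_B\big(|D(\zeta g)|^2-V\zeta^2g^2-g^2|D\zeta|^2\big)\,dx .
\end{equation}
Together with \eqref{sub} and Sobolev's inequality, this gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\nr{\zeta g}_{L^{2^*}}+\nr{D(\zeta g)}_{L^2}\le C\big(\nr{gD\zeta}_{L^2}+\nr{L_Vg}_{-1,B}\big).
\end{equation}
The first lemma says that solutions cannot concentrate where a weight is small.

\begin{lemma}[Non-concentration]\label{nonconc}
Let $V$ be subcritical in $B_{6r}$. Let $\chi\ge0$ be measurable, with $|\{x\in B_{6r}:\chi(x)<\sigma^{j+1}\}|\le c_*\sigma$ for all $\sigma\in(0,1]$. Set $b:=n(j+1)+1$. Then every $g\in W^{1,2}(B_{6r})$ satisfies
\[
\nr g_{W^{1,2}(B_{5r})}\le c\,r^{-b}\big(\nr{\chi^{1/2}g}_{L^2(B_{6r})}+\nr{L_Vg}_{-1,B_{6r}}\big),
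\]
with $c=c(n,\theta,j,c_*)$.
\end{lemma}

\begin{proof}
Let $11r/2\le s<t\le6r$. We split $B_s$ according to whether $\chi\ge\sigma^{j+1}$ or not. By H\"older's inequality and \eqref{cacc},
\[
\nr g_{L^2(B_s)}\le\sigma^{-\frac{j+1}2}\nr{\chi^{1/2}g}_{L^2(B_{6r})}
+C(c_*\sigma)^{\frac1n}\Big(\frac{\nr g_{L^2(B_t)}}{t-s}+\nr{L_Vg}_{-1,B_{6r}}\Big).
\]
Take $\sigma=(t-s)^n/c$, with $c$ so large that the coefficient of $\nr g_{L^2(B_t)}$ is at most $1/2$. Lemma \ref{iter} then bounds $\nr g_{L^2(B_{11r/2})}$, and \eqref{cacc} bounds the gradient on $B_{5r}$.
\end{proof}

Next we construct positive solutions, together with Lipschitz approximations.

\begin{lemma}[Positive solutions]\label{pos}
Let $V$ be subcritical in a ball $B$ of radius $R$.
\begin{itemize}
\item[i.] There is a unique $h^*\in1+W^{1,2}_0(B)$ with $L_Vh^*=0$, and $h^*\ge1/2$.
\item[ii.] Assume also that $V\in L^q(B)$ for some $q>1$. For each $\tau\in(0,R]$ there is a Lipschitz function $h\in1+W^{1,2}_0(B)$ such that
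\[
\nr{L_Vh}_{-1,B}\le c\tau,\qquad \nr h_{W^{1,2}(B)}\le c,\qquad \nr h_{W^{1,\infty}(B)}\le c\tau^{-P_0}.
\]
Here $P_0=P_0(n,\theta,q)$, and $c$ depends on $n,\theta,q$ and an upper bound for $\nr V_{L^q}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{sub} and the Cauchy--Schwarz inequality, $\nr V_{-1,B}\le\nr V_{L^1}^{1/2}$. The Lax--Milgram theorem gives $h^*$, with $\nr{Dh^*}_{L^2}\le C\nr V_{L^1}^{1/2}$. Let $B$ be centred at $0$ and put $\underline h:=1-(R^2-|x|^2)/(2nR^2)$. Then $1/2\le\underline h\le1$ and $L_V\underline h\le0$. Testing with $(\underline h-h^*)_+$ gives $h^*\ge\underline h$. This proves (i).

For (ii), let $T\ge R^{-2}$, and let $h$ be the solution given by (i) for the subcritical potential $V_T:=\min\{V,T\}$. Then $\nr h_{W^{1,2}}\le c$ and $|\Delta h|\le Th$. Interior and boundary elliptic estimates at scale $T^{-1/2}$ give $\nr h_{W^{1,\infty}}\le cT^n$.

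Put $\alpha:=\sqrt\eps$ and $\bar h:=h^{1+\alpha/2}$. We test the equation with $h^{1+\alpha}-1$. Since $(1+\alpha)/(1+\alpha/2)^2\ge1-\eps/4$ and $\bar h^2+h\le(1+\eps/2)(\bar h-1)^2+C$, we obtain from \eqref{sub}
\[
\Big(1-\frac\eps4\Big)\int_B|D\bar h|^2\,dx\le\int_B|V|(\bar h^2+h)\,dx\le\Big(1-\frac\eps2\Big)\int_B|D\bar h|^2\,dx+C\int_B|V|\,dx .
\]
Hence $\int_B|D\bar h|^2\le c$, and \eqref{sub} gives $\int_B|V|h^{2+\alpha}\le c$. Now $L_Vh=-(V-V_T)h$ and $0\le V-V_T\le|V|$. Therefore
\[
\nr{L_Vh}_{-1,B}^2\le\int_B(V-V_T)h^2\,dx\le c\Big(\int_{\{V>T\}}V\,dx\Big)^{\frac\alpha{2+\alpha}}\le c\,T^{-\frac{(q-1)\alpha}{2+\alpha}} .
\]
It remains to take $T=\tau^{-t}$ with $t=t(\theta,q)\ge2$ large, and $P_0:=nt$.
\end{proof}

Solutions of $L_Vg=0$ need not be bounded. They are, however, controlled pointwise by a positive solution.

\begin{lemma}[Pointwise bound]\label{dg}
Let $V$ be subcritical in $B_{2r}$. Let $h,g\in W^{1,2}(B_{2r})$ satisfy $h\ge1/2$, $L_Vh=0$ and $L_Vg=H\in L^n(B_{2r})$. Then
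\[
|g|\le C\big(r^{-n/2}\nr g_{L^2(B_{2r})}+r\nr H_{L^n(B_{2r})}\big)\,h\qquad\text{a.e. in }B_r .
\]
\end{lemma}

\begin{proof}
We use De Giorgi's iteration with multiples of $h$ as levels. Rescale so that $r=1$, and take $M>\nr H_{L^n}$. Set
\[
g_k:=\big(g-(1-2^{-k})Mh\big)_+,\qquad Y_k:=\nr{g_k}_{L^2(B_{1+2^{-k}})},\qquad S_k:=\{g_{k+1}>0\}\cap B_{1+2^{-k}} .
\]
On $S_k$ we have $g_k\ge2^{-k-2}M$, so $|S_k|^{1/2}\le2^{k+2}Y_k/M$. Let $\zeta$ be a cutoff between $B_{1+2^{-k-1}}$ and $B_{1+2^{-k}}$. Test the equation for $g-(1-2^{-k-1})Mh$ with $\zeta^2g_{k+1}$. As in \eqref{id},
\[
\eps\nr{D(\zeta g_{k+1})}_{L^2}^2\le C4^kY_k^2+\nr H_{L^n}\nr{\zeta g_{k+1}}_{L^{2^*}}|S_k|^{1/2}.
\]
Thus $\nr{\zeta g_{k+1}}_{L^{2^*}}\le C2^kY_k$, and
\[
Y_{k+1}\le|S_k|^{1/n}\nr{\zeta g_{k+1}}_{L^{2^*}}\le C4^kM^{-2/n}Y_k^{1+2/n}.
\]
If also $M\ge CY_0$, then $Y_k\to0$, that is, $g\le Mh$ in $B_1$. The same argument applies to $-g$.
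\end{proof}

\section{Removing the singular set}
We first derive the properties of minimizers that we need, and then prove Theorem \ref{T1}.

\subsection{Basic properties of minimizers}
In this subsection $\nr f_\infty\le L$ and $u$ is a minimizer of $\E_f$. Testing minimality with $(u+tX)/|u+tX|_A$, for $X\in W^{1,2}_0\cap L^\infty$, gives the Euler--Lagrange system
\begin{equation}\label{EL}
-\Delta u=\lambda Au+f,\qquad \lambda:=\Lambda-\frac{f\cdot Au}{|Au|^2},\qquad \Lambda:=\frac{\sum_\alpha|D_\alpha u|_A^2}{|Au|^2}.
\end{equation}
We call $\lambda$ the \emph{multiplier} of $u$. Note that $c^{-1}|Du|^2\le\Lambda\le c|Du|^2$ and $|\lambda-\Lambda|\le c$. If $e\in Z$, then $Au\cdot e=\theta\,u\cdot e$, so that
\begin{equation}\label{scalar}
L_{\theta\lambda}(u\cdot e)=f\cdot e\qquad\text{for all }e\in Z .
\end{equation}
For $w\in W^{1,2}_\varphi(\Omega,\m)$ the constraint gives
\begin{equation}\label{constraint}
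2Au\cdot(w-u)=-|w-u|_A^2 .
\end{equation}
Testing \eqref{EL} with $w-u$, we obtain the exact expansion
\begin{equation}\label{exact}
\E_f(w)-\E_f(u)=\frac12Q_u(w-u),\qquad Q_u(X):=\int_\Omega\big(|DX|^2-\lambda|X|_A^2\big)\,dx .
\end{equation}

\begin{remark}
Identity \eqref{exact} holds for every weak solution of \eqref{EL}. It yields the classical singular example of \cite{JK,SU84,Bal}. Let $n\ge7$ and write $x=(x',x'')\in\R^7\times\R^{n-7}$. Identify $\R^7$ with a subspace of $\ker(A-I)$, and put $u(x)=x'/|x'|$. Then \eqref{EL} holds with $f=0$ and $\lambda=6|x'|^{-2}$. By Hardy's inequality in $\R^7$, whose constant is $25/4>6$, the map $u$ is the unique minimizer for its boundary values. Its singular set is $\Omega\cap\{x'=0\}$.
\end{remark}

The following lemma is where the short axes are used.

\begin{lemma}[Hardy inequality]\label{hardy}
For all $\phi\in W^{1,2}_0(\Omega)$,
\begin{equation}\label{H1}
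\int_\Omega(|\lambda|+|Du|^2)\phi^2\,dx\le c\int_\Omega|D\phi|^2\,dx .
\end{equation}
After decreasing $r_0=r_0(n,A,L)$, every ball $B\subset\Omega$ of radius at most $r_0$ satisfies
\begin{equation}\label{H2}
\int_B|\lambda|\phi^2\,dx\le\frac2{1+\theta}\int_B|D\phi|^2\,dx\qquad\text{for all }\phi\in W^{1,2}_0(B),
\end{equation}
and $\theta\lambda$ is subcritical in $B$.
\end{lemma}

\begin{proof}
Let $X\in W^{1,2}_0\cap L^\infty$ satisfy $Au\cdot X=0$. Take $w=(u+tX)/|u+tX|_A$ in \eqref{exact}, divide by $t^2$ and let $t\to0$. This gives $Q_u(X)\ge0$.

Let $\nu:=Au/|Au|$, and let $\xi_1,\dots,\xi_m$ be an orthonormal basis of $\ker(A-I)$. Put $\nu_k:=\nu\cdot\xi_k$ and $\nu':=(\nu_1,\dots,\nu_m)$. For $\phi\in C_c^\infty(\Omega)$ we use the tangent fields $X_k:=\phi\,(\xi_k-\nu_k\nu)$. Since $A\xi_k=\xi_k$ and $0\le A\le I$,
\[
\sum_k|X_k|_A^2=\phi^2\big(m-2|\nu'|^2+|\nu'|^2|\nu|_A^2\big)\in[(m-2)\phi^2,\,m\phi^2].
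\]
Moreover,
\begin{align*}
\sum_k|DX_k|^2&=(m-|\nu'|^2)|D\phi|^2-2\phi\,D\phi\cdot\sum_k\nu_kD\nu_k+\phi^2\big(|D\nu'|^2+|\nu'|^2|D\nu|^2\big)\\
&\le m|D\phi|^2+3\phi^2|D\nu|^2 .
\end{align*}
As $A^2\le A$, we have $|D\nu|^2\le|ADu|^2/|Au|^2\le\Lambda$. Summing the inequalities $Q_u(X_k)\ge0$ yields
\[
\int_\Omega\Lambda\phi^2\,dx\le\frac m{m-5}\int_\Omega|D\phi|^2\,dx+c\int_\Omega\phi^2\,dx .
\]
This extends to $W^{1,2}_0(\Omega)$ by density. By (M1), $m/(m-5)<2/(1+\theta)$, so \eqref{H1} and \eqref{H2} follow from Poincar\'e's inequality. Finally, $2\theta/(1+\theta)=1-\eps$ and $\lambda\ge-c$.
\end{proof}

Higher integrability of constrained minimizers is classical \cite{HKL,DF}. We need an exponent that is independent of $N$, so we give a proof.

\begin{lemma}[Higher integrability]\label{gehring}
There is $q=q(n,\theta)\in(1,2]$ such that
\[
\nr{\lambda}_{L^q(U)}+\nr{|Du|^2}_{L^q(U)}\le c\qquad\text{for every }U\Subset\Omega .
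\]
\end{lemma}

\begin{proof}
Let $B_{2\rr}\subset\Omega$ with $2\rr\le r_0$. Let $\bar u$ be the mean of $u$ on $B_{2\rr}$, and put $X:=u-\bar u$. Then
\[
2Au\cdot X=|X|_A^2+1-|\bar u|_A^2=|X|_A^2+\fint_{B_{2\rr}}|X|_A^2\,dx .
\]
Test \eqref{EL} with $\zeta^2X$, where $\zeta$ is a cutoff between $B_\rr$ and $B_{2\rr}$. Applying \eqref{H2} to the components of $\zeta X$ and to $\zeta$, we get
\[
\int|D(\zeta X)|^2\,dx\le\frac1{1+\theta}\int|D(\zeta X)|^2\,dx+\frac C{\rr^2}\int_{B_{2\rr}}|X|^2\,dx+c\rr^n .
\]
We absorb the first term on the right. The Sobolev--Poincar\'e inequality holds with a constant independent of $N$, because $|X(x)|\le C\int_{B_{2\rr}}|Du(y)||x-y|^{1-n}dy$. Hence
\[
\fint_{B_\rr}|Du|^2\,dx\le C\Big(\fint_{B_{2\rr}}|Du|^{\frac{2n}{n+2}}\,dx\Big)^{\frac{n+2}n}+c ,
\]
and Gehring's lemma applies.
\end{proof}

The next lemma is where the number of long axes is used.

\begin{lemma}[Unused directions]\label{rank}
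For every integer $\ell\ge1$ there is $D=D(n,\theta,\ell)$ with the following property. Let $f\in C^\infty(\overline\Omega,\R^N)$ and $U\Subset\Omega$. There are $c,\rr_0>0$ such that, for all $x\in U$ and $\rr\le\rr_0/2$, every subspace $E\subset Z$ with $\dim E\ge D$ contains a unit vector $e$ with
\[
\nr{u\cdot e}_{W^{1,2}(B_\rr(x))}+\nr{f\cdot e}_{L^\infty(B_\rr(x))}\le c\rr^\ell .
\]
\end{lemma}

\begin{proof}
All balls are centred at $x$. Let $E'$ be the space of those $e\in E$ for which $f\cdot e$ and all its derivatives of order at most $\ell$ vanish at $x$. Its codimension in $E$ is at most $\binom{n+\ell}n$. For $e\in E'$ we have $|f\cdot e|\le c_1\rr^{\ell+1}|e|$ in $B_\rr$, with $c_1$ independent of $x\in U$. Choose $\rr_0\le r_0$ with $\rr_0<\operatorname{dist}(U,\partial\Omega)$ and $c_1\rr_0^2\le1$. For $\rr\le\rr_0$ define a positive definite quadratic form on $E'$ by
\[
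\mathcal N_\rr(e):=\rr^{-n}\int_{B_\rr}(u\cdot e)^2\,dy+\rr^{2\ell+2}|e|^2 .
\]
By \eqref{scalar}, Lemma \ref{hardy} and \eqref{cacc},
\begin{equation}\label{Ncacc}
\rr^{2-n}\int_{B_{3\rr/4}}|D(u\cdot e)|^2\,dy\le C\mathcal N_\rr(e).
\end{equation}
For small $s>0$, cover $B_{\rr/2}$ by $M=M(n,s)$ non-overlapping cubes of side $s\rr$ contained in $B_{3\rr/4}$. Suppose that $u\cdot e$ has mean zero on each cube. Poincar\'e's inequality and \eqref{Ncacc} then give
\[
(\rr/2)^{-n}\int_{B_{\rr/2}}(u\cdot e)^2\,dy\le Cs^2\mathcal N_\rr(e)\le4^{-\ell-1}\mathcal N_\rr(e),
\]
provided that $s=s(n,\theta,\ell)$ is small enough. Thus $\mathcal N_{\rr/2}\le2^{-2\ell-1}\mathcal N_\rr$ on a subspace of codimension at most $M$. On all of $E'$ we have $\mathcal N_{\rr/2}\le2^n\mathcal N_\rr$.

Take $D:=\binom{n+\ell}n+M(n+2\ell+1)$. Then $k:=\dim E'\ge M(n+2\ell+1)$, and the min--max principle gives
\[
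\det\mathcal N_{\rr/2}\le2^{nM}\,2^{-(2\ell+1)(k-M)}\det\mathcal N_\rr\le4^{-\ell k}\det\mathcal N_\rr .
\]
We iterate, starting from $\mathcal N_{\rr_0}(e)\le c|e|^2$. For each radius $\rr=2^{-i}\rr_0$, the least eigenvalue of $\mathcal N_\rr$ is at most $c\rr^{2\ell}$. A corresponding unit eigenvector, together with \eqref{Ncacc}, gives the claim on $B_{\rr/2}$. Other radii are comparable to one of these.
\end{proof}

Finally, a small change of the field makes a given minimizer strict.

\begin{lemma}[Pinning]\label{pin}
Let $f\in C^j(\overline\Omega,\R^N)$. There is a bounded function $\chi\ge0$ on $\Omega$ such that $\chi Au\in C^j(\overline\Omega,\R^N)$ and
\begin{equation}\label{chi}
|\{\chi<\sigma^{j+1}\}|\le c\sigma\qquad\text{for all }\sigma\in(0,1].
\end{equation}
For every $r>0$ and every $w\in W^{1,2}_\varphi(\Omega,\m)$,
\begin{equation}\label{strict}
\E_{f+r\chi Au}(w)-\E_{f+r\chi Au}(u)\ge\frac r2\int_\Omega\chi|w-u|_A^2\,dx .
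\end{equation}
\end{lemma}

\begin{proof}
Consider the radii $\rr_k:=2^{-k}\le r_0/8$. Call a point $y\in\rr_kn^{-1/2}\mathbb Z^n$ good if $B_{8\rr_k}(y)$ satisfies the hypotheses of Proposition \ref{epsreg}. Fix $\zeta\in C_c^\infty(B_2(0))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1(0)$. Put
\[
\chi_k(x):=\sum_{y\ \mathrm{good}}\zeta\Big(\frac{x-y}{\rr_k}\Big),\qquad \chi:=\sum_k\rr_k^{j+1}\chi_k .
\]
By Proposition \ref{epsreg} and bounded overlap, $\nr{\chi_kAu}_{C^j}\le c\rr_k^{-j}$. So the series for $\chi Au$ converges in $C^j$.

The set $\Omega\cap\{\chi_k<1\}$ is covered by the balls $B_{\rr_k}(y)$ with $y$ not good. Those with $B_{8\rr_k}(y)\not\subset\Omega$ cover a part of $\Omega$ of measure at most $c\rr_k$, since $\Omega$ is Lipschitz. There are at most $c\rr_k^{2-n}$ others, since $Du\in L^2$. Choosing $k$ with $\sigma\le\rr_k<2\sigma$ proves \eqref{chi} for small $\sigma$, and hence for all $\sigma\le1$. Inequality \eqref{strict} follows from \eqref{constraint} and the minimality of $u$.
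\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S32}
The argument has seven steps. Fix $\Omega'\Subset\Omega''\Subset\Omega$ and put $L:=\nr{f_0}_\infty+1$. The construction depends on a small radius $r$. No constant $c$ below depends on $r$, on the index $i$ or on the minimizer $v$.

\step{Step 1: parameters.}
With $b$ from Lemma \ref{nonconc} and $q$ from Lemma \ref{gehring}, set
\[
b_1:=2b+n+3,\qquad b_2:=b_1+n+2,\qquad a:=2b+b_2+n+2,\qquad \gamma:=\frac{q-1}{4q(j+2)} .
\]
With $P_0$ from Lemma \ref{pos}, set $P:=\max\{P_0+1,\,3j+2n+2\}$. Choose an integer $d$ with $d\ge2P+2$ and $\gamma d\ge P+1$. All these numbers are structural. We put
\[
\tau:=r^a,\qquad \delta:=\tau^d,\qquad \ell:=nad .
\]

Let $x_i$ be the points of $rn^{-1/2}\mathbb Z^n$ at distance at most $r/2$ from $\overline{\Omega'}$, and write $B^i_s:=B_s(x_i)$. There are at most $cr^{-n}$ of them, and the closed balls $\overline{B^i_{r/2}}$ cover $\overline{\Omega'}$. For small $r$ we have $B^i_{6r}\subset\Omega''$. Each ball $B^i_{6r}$ meets at most $J=J(n)$ others. We define
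\[
K_0:=D(n,\theta,\ell)+J ,
\]
which depends only on $n,\theta,j$.

\step{Step 2: choice of directions.}
Let $\chi$ be given by Lemma \ref{pin} for $f_0$ and $u$, and put
\[
f_1:=f_0+r\chi Au .
\]
By \eqref{strict}, $u$ minimizes $\E_{f_1}$. From now on $\lambda$ and $Q_u$ refer to the field $f_1$, and $V:=\theta\lambda$.

We choose unit vectors $e_i\in Z$ one after the other. At each stage we apply Lemma \ref{rank}, with the field $f_0$ and $\rr=6r$, to the orthogonal complement in $Z$ of the vectors already chosen for the neighbouring balls. Thus
\begin{equation}\label{orth}
e_i\cdot e_k=0\qquad\text{if }i\ne k\text{ and }B^i_{6r}\cap B^k_{6r}\ne\emptyset .
\end{equation}
Write $u_i:=u\cdot e_i$. Since $u$ is bounded, $\nr{u_i}_{L^n(B^i_{6r})}\le c\nr{u_i}_{L^2(B^i_{6r})}^{2/n}\le cr^{2\ell/n}=c\delta^2$. Hence
\begin{equation}\label{small}
\nr{u_i}_{W^{1,2}(B^i_{6r})}+\nr{f_1\cdot e_i}_{L^n(B^i_{6r})}\le c\delta^2 .
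\end{equation}

\step{Step 3: the new field.}
By Lemmas \ref{hardy} and \ref{gehring}, we can apply Lemma \ref{pos} (ii) to $V$ in $B^i_{4r}$, with the above $\tau$. Call the resulting function $h_i$. Take $\zeta_i\in C_c^\infty(B^i_{7r/2})$ with $0\le\zeta_i\le1$, $\zeta_i=1$ on $B^i_{3r}$ and $r|D\zeta_i|+r^2|D^2\zeta_i|\le C$. Put $\psi_i:=\zeta_ih_i$. Then
\[
L_V\psi_i=\zeta_iL_Vh_i+G_i,\qquad G_i:=-2D\zeta_i\cdot Dh_i-h_i\Delta\zeta_i,\qquad \nr{G_i}_{L^2}\le cr^{-2}.
\]
Let $F_i$ be the mollification of $G_i$ at scale $\tau r^2$. Then $F_i\in C_c^\infty(B^i_{4r}\setminus\overline{B^i_{2r}})$ and $\nr{F_i-G_i}_{-1,B^i_{6r}}\le c\tau r^2\nr{G_i}_{L^2}$. Using $r\ge\tau$, we obtain
\begin{gather}
\nr{F_i-L_V\psi_i}_{-1,B^i_{6r}}\le c\tau,\qquad \nr{F_i}_{L^2}\le cr^{-2},\qquad \nr{\psi_i}_{W^{1,2}}\le cr^{-1},\label{F1}\\
\nr{h_i}_{L^\infty}+\nr{\psi_i}_{W^{1,\infty}}+\nr{F_i}_{C^j}\le c\tau^{-P}.\label{F2}
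\end{gather}
Define
\[
\psi:=\sum_i\psi_ie_i,\qquad F:=\sum_iF_ie_i,\qquad f:=f_1+\delta F .
\]
By bounded overlap,
\begin{equation}\label{fclose}
\nr{f-f_0}_{C^j}\le cr+c\delta\tau^{-P}\le cr .
\end{equation}
In particular $\nr f_\infty\le L$ for small $r$. By \eqref{orth}, we have $\psi\cdot e_i=\psi_i$ and $F\cdot e_i=F_i$ on $B^i_{6r}$.

\step{Step 4: comparison with $u$.}
Let $v$ be any minimizer of $\E_f$, with multiplier $\lambda'$. Put
\[
V':=\theta\lambda',\qquad w:=v-u,\qquad g_i:=v\cdot e_i .
\]
By Lemma \ref{hardy}, $V'$ is subcritical in $B^i_{6r}$. By \eqref{scalar},
\begin{equation}\label{gi}
L_{V'}g_i=f_1\cdot e_i+\delta F_i\qquad\text{in }B^i_{6r}.
\end{equation}
Let $Y:=\max_i\nr{g_i}_{W^{1,2}(B^i_{5r})}$. From $\E_f(v)\le\E_f(u)$, \eqref{strict}, \eqref{small} and \eqref{F1} we get
\[
r\int_\Omega\chi|w|^2\,dx\le c\delta\sum_i\int F_i(g_i-u_i)\,dx\le c\delta r^{-n-2}(Y+\delta^2).
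\]
On the other hand, Lemma \ref{nonconc}, \eqref{chi}, \eqref{small} and \eqref{gi} give
\[
Y\le cr^{-b}\big(\nr{\chi^{1/2}w}_{L^2(\Omega)}+\delta r^{-2}\big).
\]
Combining the two by Young's inequality, we find
\begin{equation}\label{Y}
Y\le c\delta r^{-b_1},\qquad \int_\Omega\chi|w|^2\,dx\le c\delta^2r^{-2b_1}\le c\delta .
\end{equation}

We next show that $V'$ is close to $V$. By \eqref{chi} and the boundedness of $w$, we have $\nr w_{L^2}^2\le c\sigma+c\delta\sigma^{-j-1}$ for all $\sigma\in(0,1]$. Taking $\sigma=\delta^{1/(j+2)}$ and interpolating with the $L^\infty$-bound gives
\[
\nr w_{L^{q/(q-1)}(\Omega)}\le c\delta^{4\gamma}.
\]
Subtract the systems \eqref{EL} for $v$ and $u$, and test with $\zeta^2w$, where $\zeta\in C_c^\infty(\Omega)$ is a fixed cutoff equal to one on $\Omega''$. By Lemma \ref{gehring},
\begin{equation}\label{Dw}
\int_{\Omega''}\big(|Dw|^2+|w|^2\big)\,dx\le c\int_{\operatorname{supp}\zeta}(1+|\lambda|+|\lambda'|)\,|w|\,dx\le c\delta^{4\gamma}.
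\end{equation}
The formula for the multiplier gives
\[
|V'-V|\le c(|Du|+|Dv|)|Dw|+c(1+|Du|^2)|w|+c\delta|F| .
\]
Since $\delta|F|\le c\delta^{1/2}$, it follows that $\nr{V'-V}_{L^1(\Omega'')}\le c\delta^{2\gamma}$.

Let $B$ be one of the balls $B^i_{4r}$, $B^i_{6r}$, and let $z$ be a bounded function on $B$. The Cauchy--Schwarz inequality and \eqref{sub}, applied to both $V$ and $V'$, give
\[
\nr{(V'-V)z}_{-1,B}\le c\nr z_{L^\infty}\nr{V'-V}_{L^1(B)}^{1/2}\le c\nr z_{L^\infty}\delta^\gamma .
\]
We take $z=\psi_i$ and $z=h_i$, and recall that $\delta^\gamma\tau^{-P}\le\tau$. This yields
\begin{equation}\label{F3}
\nr{F_i-L_{V'}\psi_i}_{-1,B^i_{6r}}+\nr{L_{V'}h_i}_{-1,B^i_{4r}}\le c\tau .
\end{equation}

\step{Step 5: two-sided comparison.}
We now prove that $v-u$ agrees with $\delta\psi$ up to a much smaller error:
\begin{equation}\label{key}
\int_\Omega\chi|w-\delta\psi|^2\,dx\le c\delta^2\tau r^{-b_2}.
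\end{equation}
To this end we move $u$ forward and $v$ backward, setting
\[
\hat u:=\frac{u+\delta\psi}{|u+\delta\psi|_A}=:u+\delta\psi+R_u,\qquad
\hat v:=\frac{v-\delta\psi}{|v-\delta\psi|_A}=:v-\delta\psi+R_v .
\]
Both maps belong to $W^{1,2}_\varphi(\Omega,\m)$, because $\delta|\psi|\le c\tau$ and $\psi$ is Lipschitz with compact support.

We first bound the remainders. By \eqref{orth}, $|v-\delta\psi|_A^2=1+s$, where
\[
s=\sum_is_i,\qquad s_i:=-2\delta\theta\,\psi_ig_i+\delta^2\theta\,\psi_i^2\in W^{1,2}_0(B^i_{4r}).
\]
By \eqref{F2}, \eqref{Y} and $a\ge n+b_1$,
\[
\nr{Ds}_{L^2}\le cr^{-n}\delta^2\big(\tau^{-P}r^{-b_1}+\tau^{-2P}\big)\le c\delta^2\tau^{-2P-1}\le c\delta\tau .
\]
Now $R_v=\big((1+s)^{-1/2}-1\big)(v-\delta\psi)$, with $|s|\le1/2$ and $\delta|D\psi|\le c$. Hence
\[
|R_v|+|DR_v|\le c|Ds|+c|s|(1+|Dv|).
\]
We bound $\nr{s\,Dv}_{L^2}$ by \eqref{H1}. The same argument applies to $R_u$, with \eqref{small} in place of \eqref{Y}. Thus
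\begin{equation}\label{R}
\nr{R_u}_{W^{1,2}(\Omega)}+\nr{R_v}_{W^{1,2}(\Omega)}\le c\delta\tau .
\end{equation}

We have $\E_{f_1}(\cdot)=\E_f(\cdot)+\delta\int F\cdot(\cdot)\,dx$ and $\E_f(\hat u)\ge\E_f(v)$. Using \eqref{strict}, and then \eqref{exact} for both $u$ and $v$, we obtain
\begin{align}
\frac r2\int_\Omega\chi|\hat v-u|_A^2\,dx
&\le\big[\E_{f_1}(\hat u)-\E_{f_1}(u)\big]+\big[\E_f(\hat v)-\E_f(\hat u)\big]+\delta\int_\Omega F\cdot(\hat v-\hat u)\,dx\nonumber\\
&\le\frac12Q_u(\hat u-u)+\frac12Q_v(\hat v-v)+\delta\int_\Omega F\cdot(w-2\delta\psi+R_v-R_u)\,dx .\label{four}
\end{align}
We evaluate the terms on the right. Put
\[
S:=\int_\Omega F\cdot\psi\,dx=\sum_i\int F_i\psi_i\,dx,\qquad \omega:=\delta^2\tau r^{-n-b_1-1},
\]
and write $O(\omega)$ for a quantity bounded by $c\omega$.

Since $A\psi=\theta\psi$, property \eqref{orth} gives $Q_u(\psi)=\sum_i\langle L_V\psi_i,\psi_i\rangle$ and $Q_v(\psi)=\sum_i\langle L_{V'}\psi_i,\psi_i\rangle$. By \eqref{F1} and \eqref{F3}, both differ from $S$ by at most $c\tau r^{-n-1}$. By \eqref{H1}, the forms $Q_u$ and $Q_v$ are bounded on $W^{1,2}_0(\Omega,\R^N)$, uniformly in $r$. Since $\nr{D\psi}_{L^2}\le cr^{-n-1}$, estimate \eqref{R} gives
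\begin{equation}\label{QQ}
Q_u(\hat u-u)=\delta^2S+O(\omega),\qquad Q_v(\hat v-v)=\delta^2S+O(\omega).
\end{equation}

For the term containing $w$, take a cutoff $\tilde\zeta_i$ between $B^i_{4r}$ and $B^i_{5r}$. By \eqref{F3} and \eqref{Y},
\[
\big|\langle F_i-L_{V'}\psi_i,\tilde\zeta_ig_i\rangle\big|\le c\tau\delta r^{-b_1-1}.
\]
By symmetry of $L_{V'}$ and \eqref{gi},
\[
\langle L_{V'}\psi_i,\tilde\zeta_ig_i\rangle=\langle L_{V'}g_i,\psi_i\rangle=\delta\int F_i\psi_i\,dx+\int(f_1\cdot e_i)\psi_i\,dx .
\]
By \eqref{small} and \eqref{F1}, the last integral and $\int F_iu_i\,dx$ are both bounded by $c\delta^2r^{-2}$. Summing over $i$ gives
\begin{equation}\label{Fw}
\delta\int_\Omega F\cdot w\,dx=\delta^2S+O(\omega).
\end{equation}
Finally, $\delta\int F\cdot(R_v-R_u)\,dx=O(\omega)$ by \eqref{F1} and \eqref{R}.

We insert \eqref{QQ} and \eqref{Fw} into \eqref{four}. The leading terms add up to $(\frac12+\frac12+1-2)\delta^2S=0$, so the right-hand side is $O(\omega)$. Since $\hat v-u=w-\delta\psi+R_v$, this proves \eqref{key}.

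\step{Step 6: a positive component on each ball.}
On $B^i_{6r}$ we have
\[
g_i-\delta\psi_i=(w-\delta\psi)\cdot e_i+u_i,\qquad L_{V'}(g_i-\delta\psi_i)=f_1\cdot e_i+\delta(F_i-L_{V'}\psi_i).
\]
Lemma \ref{nonconc}, together with \eqref{small}, \eqref{F3} and \eqref{key}, gives
\[
\nr{g_i-\delta\psi_i}_{L^2(B^i_{5r})}\le c\delta\tau^{1/2}r^{-b-b_2/2}=c\delta r^{1+n/2}.
\]
Let $h_i^*\ge1/2$ be the solution of $L_{V'}h_i^*=0$ in $B^i_{4r}$ given by Lemma \ref{pos} (i). Since $h_i-h_i^*\in W^{1,2}_0(B^i_{4r})$, estimates \eqref{sub} and \eqref{F3} give $\nr{h_i-h_i^*}_{L^2}\le c\tau$. On $B^i_{2r}$ we have $\psi_i=h_i$ and $F_i=0$. Therefore
\[
\nr{g_i-\delta h_i^*}_{L^2(B^i_{2r})}\le c\delta r^{1+n/2},\qquad L_{V'}(g_i-\delta h_i^*)=f_1\cdot e_i\quad\text{in }B^i_{2r}.
\]
By Lemma \ref{dg} and \eqref{small}, $|g_i-\delta h_i^*|\le c\delta r\,h_i^*$ in $B^i_r$. For small $r$ this gives $g_i\ge\delta h_i^*/2$ there. Since $g_i\le c$, we conclude that
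\begin{equation}\label{hbound}
\frac12\le h_i^*\le\frac c\delta\qquad\text{a.e. in }B^i_r .
\end{equation}

\step{Step 7: the gradient bound.}
Let $x\in\overline{\Omega'}$, and choose $i$ with $B_{r/2}(x)\subset B^i_r$. For $\phi\in C_c^\infty(B^i_r)$ with $\phi\ge0$, test $L_{V'}h_i^*=0$ with $\phi/h_i^*$. By \eqref{hbound},
\[
\int V'\phi\,dy\le\int D\log h_i^*\cdot D\phi\,dy\le c\log(1/\delta)\,\nr{\Delta\phi}_{L^1}.
\]
Take $\phi(y)=\zeta(y)(|y-x|^2+t^2)^{(2-n)/2}$, where $t>0$ and $\zeta$ is a standard cutoff between $B_{r/4}(x)$ and $B_{r/2}(x)$. Then $\nr\phi_{L^1}+\nr{\Delta\phi}_{L^1}\le C$, uniformly in $t$ and $r$. We use $V'\ge c^{-1}|Dv|^2-c$ and let $t\to0$. This yields
\[
\sum_{k\ge2}(2^{-k}r)^{2-n}\int_{B_{2^{-k}r}(x)}|Dv|^2\,dy\le2\int_{B_{r/4}(x)}\frac{|Dv|^2}{|y-x|^{n-2}}\,dy\le c\log\frac1\delta .
\]
Some term with $k\le c\log(1/\delta)$ is therefore at most $\eps_0$. By Proposition \ref{epsreg}, $x$ is a regular point of $v$, and
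\[
|Dv(x)|\le c2^kr^{-1}\le r^{-c}.
\]
By \eqref{fclose} and \eqref{Dw}, both $\nr{f-f_0}_{C^j}$ and $\nr{v-u}_{W^{1,2}(\Omega')}$ are at most $c_2r$, with $c_2$ independent of $r$. Taking $r=\eta/c_2$ completes the proof. \qed

\section{Generic regularity}
It remains to show that regularity is an open condition on the field, and to apply Baire's theorem.

\subsection{Compactness of minimizers}

\begin{lemma}\label{comp}
Let $f_k\to f$ in $L^\infty(\Omega,\R^N)$, and let $v_k$ be a minimizer of $\E_{f_k}$. Then a subsequence of $(v_k)$ converges strongly in $W^{1,2}(\Omega,\R^N)$ to a minimizer $u$ of $\E_f$. If $x_k$ is a singular point of $v_k$ and $x_k\to x\in\Omega$, then $x$ is a singular point of $u$.
\end{lemma}

\begin{proof}
A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $u\in W^{1,2}_\varphi(\Omega,\m)$. For every competitor $w$,
\[
\E_f(u)\le\liminf_k\E_{f_k}(v_k)\le\limsup_k\E_{f_k}(v_k)\le\E_f(w).
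\]
So $u$ is a minimizer. Taking $w=u$ shows that $\nr{Dv_k}_{L^2}\to\nr{Du}_{L^2}$, and the convergence is strong.

Suppose that $x$ is regular for $u$. Then $\rr^{2-n}\int_{B_\rr(x)}|Du|^2<\eps_0$ for some small $\rr$. The same holds for $v_k$ when $k$ is large. By Proposition \ref{epsreg}, $v_k$ has no singular point in $B_{\rr/2}(x)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
For $\Omega'\Subset\Omega$, let $\mathcal S(\Omega')$ be the set of fields described in (i). It is closed by Lemma \ref{comp}. Smooth fields are dense in $C^j(\overline\Omega,\R^N)$. By Theorem \ref{T1}, each of them is a limit of fields outside $\mathcal S(\Omega')$. This proves (i).

For an integer $k\ge1$, let $\mathcal D_k$ be the set of fields $f$ such that $\E_f$ has two minimizers at $L^2$-distance at least $1/k$. It is closed by Lemma \ref{comp}. Let $f\in C^j(\overline\Omega,\R^N)$, let $u$ minimize $\E_f$, and let $\chi$ be given by Lemma \ref{pin}. By \eqref{chi}, $\chi>0$ almost everywhere. By \eqref{strict}, $u$ is then the only minimizer for the field $f+r\chi Au$, for every $r>0$. Letting $r\to0$ shows that $\mathcal D_k$ is nowhere dense.

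Let $\Omega_k\Subset\Omega$ be an exhaustion of $\Omega$. By Baire's theorem, the complement of $\bigcup_k\big(\mathcal S(\Omega_k)\cup\mathcal D_k\big)$ is a dense $G_\delta$ set. For $f$ in this set the minimizer is unique and has no singular point in $\Omega$. By Proposition \ref{epsreg} it belongs to $C^{j+1,\beta}_{\loc}(\Omega,\m)$ for every $\beta\in(0,1)$. This proves (ii). \qed

\end{document}
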